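\documentclass{amsart}
\usepackage{amssymb,mathrsfs,tikz-cd}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=black]{hyperref}

\renewcommand{\O}{\mathcal O}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\A}{\mathbf A}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fg}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fH}{\mathfrak H}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fBun}{\mathfrak{Bun}}
\newcommand{\fHig}{\mathfrak{Hig}}
\newcommand{\cX}{\mathcal X}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\CH}{\mathscr H}
\newcommand{\CP}{\mathscr P}
\newcommand{\CBun}{\mathscr{B}un}
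\newcommand{\CHig}{\mathscr{H}ig}
\newcommand{\rH}{\mathrm H}
\newcommand{\isom}{\xrightarrow{\ \sim\ }}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\HTlog}{HTlog}

\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\title{Integral models in $p$-adic non-abelian Hodge theory for curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a smooth projective curve $X$ over $\mathbb C_p$, Heuer and Xu have shown that the moduli stack of v-$G$-bundles is a twist of the moduli stack of $G$-Higgs bundles. Assume that $X$ has positive genus, and that $G=\GL_n$ or $p$ is prime to the order of the Weyl group. Over the closed ball of radius $|p|^{1/(p-1)}$ in the Hitchin base, we refine their theorem to an isomorphism of formal stacks over the ring of integers. Its special fibre is the mod $p$ non-abelian Hodge correspondence of Chen and Zhu, in a logarithmic form if $X$ has bad reduction. We prove that the radius is optimal, and compute the order of the twist over every ball. Over the larger balls we still construct formal models of the stack of v-bundles. Their special fibres alternate between Higgs bundles and connections.
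\end{abstract}

\maketitle

\section{Introduction}
Let $K$ be a complete algebraically closed extension of $\mathbb Q_p$, with ring of integers $\O_K$, maximal ideal $\fm$ and residue field $k$. Let $X$ be a connected smooth projective curve of genus $g\geq 1$ over $K$, and let $G$ be a connected reductive group. The main theorem of Heuer and Xu \cite{HX} gives a geometric form of Faltings' $p$-adic Simpson correspondence \cite{Fal}. It is a canonical equivalence of v-stacks
\begin{equation}\label{eq:HX}
\mathscr S:\CH\times^{\CP}\CHig_G\isom \CBun_{G,v}
\end{equation}
over the Hitchin base $\A$. Here $\CHig_G$ and $\CBun_{G,v}$ classify $G$-Higgs bundles and v-$G$-bundles on $X$, and $\CH$ is a torsor under a Picard stack $\CP\to\A$.

For a smooth projective curve $Y$ over $k$, with Frobenius twist $Y'$, Chen and Zhu \cite{CZ} had earlier found an equivalence of the same shape, extending work of Groechenig \cite{Gro}:
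\begin{equation}\label{eq:CZ}
\CH_Y\times^{\CP_{Y'}}\mathrm{Higgs}_G(Y')\isom \mathrm{LocSys}_G(Y).
\end{equation}
In \cite[\S1.7]{HX}, Heuer and Xu suggest that the two theories should be related, and leave the relation open. In this article we construct a twisted isomorphism over $\O_K$ which gives \eqref{eq:HX} on the generic fibre and \eqref{eq:CZ} on the special fibre. We also determine exactly over which balls in $\A$ such a refinement exists.

\subsection{The twisted isomorphism over $\O_K$}
We regard $G$ as a split group over $\Z_p$, with Weyl group $W$. Throughout, we assume that
\begin{equation}\label{eq:hyp}
G=\GL_n\qquad\text{or}\qquad p\nmid |W|.
\end{equation}
Fix a semistable model $\fX$ of $X$ in the sense of \S\ref{s:setup}; one always exists. Its Hitchin base $\fA$ is a formal affine space over $\O_K$. The action of $\Gm$ on $\A$ gives closed balls
\[\A(s):=a\cdot\fA_\eta\subseteq\A,\qquad a\in K^\times,\quad s=|a|,\]
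which exhaust $\A$ and do not depend on $\fX$. We set $s_0:=|\zeta_p-1|=|p|^{1/(p-1)}$.

Let $\cX\to\fX$ be the twisted curve with stabiliser $\mu_p$ at each node. Its generic fibre is $X$, and $\cX=\fX$ if $\fX$ is smooth. Let $\fHig_G\to\fA$ be the formal stack of $G$-Higgs bundles on $\cX$, and let $\fP\to\fA$ be Ng\^o's Picard stack of torsors on $\cX$ under the regular centraliser. Finally, let $Y_m$ be the curve over $k$ whose $m$-th Frobenius twist is $\fX_k$. Higgs fields and connections on nodal curves take values in the dualising sheaf.

\begin{theorem}[Theorem \ref{t:main}]\label{t:intro-main}
Let $\rho=\zeta_p-1$. There are a formal algebraic stack $\fBun_{G,\rho}\to\fA$, a $\fP$-torsor $\fH$ for the \'etale topology of $\fA$, and a canonical equivalence over $\fA$
\[\fS:\fH\times^{\fP}\fHig_G\isom\fBun_{G,\rho}\]
with the following properties.
\begin{enumerate}
\item Forgetting integral structures gives a $2$-commutative square over $\fA_\eta\simeq\A(s_0)\subseteq\A$:
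\[\begin{tikzcd}
(\fH\times^{\fP}\fHig_G)_\eta\arrow[r,"\fS_\eta"]\arrow[d]&(\fBun_{G,\rho})_\eta\arrow[d]\\
\CH\times^{\CP}\CHig_G\arrow[r,"\mathscr S"]&\CBun_{G,v}.
\end{tikzcd}\]
\item The special fibre of $\fBun_{G,\rho}\to\fA$ is the stack of $G$-bundles with connection on $Y_1$, with the Hitchin map defined by the $p$-curvature. In the setting of \cite{CZ}, that is, for $\fX$ smooth, $g\geq2$ and $p\nmid|W|$, the special fibre of $\fS$ is \eqref{eq:CZ} for $Y=Y_1$.
\end{enumerate}
\end{theorem}

In \cite[\S4.2]{HX}, the canonical Higgs field of a v-bundle is described as an analogue of the $p$-curvature. We find that, after division by a constant of absolute value $s_0$, it reduces to the $p$-curvature.

\subsection{The order of the twist}
One would like to have Theorem \ref{t:intro-main} over every ball $\A(s)$. Our second result shows that this is impossible, and measures the non-triviality of \eqref{eq:HX} on the whole Hitchin base.

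\begin{theorem}[Theorem \ref{t:order}]\label{t:intro-order}
Let $G\neq1$ and $s\in|K^\times|$.
\begin{enumerate}
\item The restrictions of $\CHig_G$ and $\CBun_{G,v}$ to $\A(s)$ are isomorphic over $\A(s)$ if and only if $s<s_0$.
\item They become isomorphic over the generic fibre of some \'etale (or smooth) cover of the formal model $\fA$ of $\A(s)$ if and only if $s\leq s_0$.
\item The torsor $\CH|_{\A(s)}$ has order exactly $p^m$, where $m\geq0$ is minimal with $|p|^ms<s_0$.
\end{enumerate}
\end{theorem}

\subsection{Models over the larger balls}
Although the twisted isomorphism has no integral extension beyond $s_0$, the stack of v-bundles does. For $0\neq\rho\in\fm$, set $s(\rho):=\max_{n\geq1}|\rho^n/n|$. Every $s\in|K^\times|$ is of this form.

\begin{theorem}[Theorem \ref{t:models}]\label{t:intro-models}
For each $\rho$ there is a formal algebraic stack $\fBun_{G,\rho}\to\fA$ with a morphism $(\fBun_{G,\rho})_\eta\to\CBun_{G,v}$ over $\fA_\eta\simeq\A(s(\rho))$. Its special fibre is the following stack, where $m\geq1$:
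\[\begin{array}{c|c|l}
\rho&s=s(\rho)&\text{special fibre}\\ \hline
|\rho|<|\zeta_p-1|&s<s_0&G\text{-Higgs bundles on }\fX_k\\
|\rho|=|\zeta_{p^m}-1|&s=|p|^{1-m}s_0&G\text{-bundles with connection on }Y_m\\
|\zeta_{p^m}-1|<|\rho|<|\zeta_{p^{m+1}}-1|&|p|^{1-m}s_0<s<|p|^{-m}s_0&G\text{-Higgs bundles on }Y_m.
\end{array}\]
A v-vector bundle of rank $n$ on $X$ has Hitchin image in $\A(s(\rho))$ if and only if it comes from $\fBun_{\GL_n,\rho}(\O_K)$ after subdividing the nodes of $\fX$. No change of model is needed if $\fX$ is smooth.
\end{theorem}

The $\O_K$-points of $\fBun_{\GL_n,\rho}$ are the $\O^+$-lattices that are, Zariski-locally on $\fX$, trivial modulo every $\rho'$ with $|\rho'|>|\rho|$. In a toric chart they correspond to modules with a difference operator $(\gamma-1)/\rho$ on a finite layer of the toric tower. For $\rho=\zeta_{p^m}-1$ this is a $q$-connection at $q=\zeta_{p^m}$, with no nilpotence condition.

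The main difficulty is to change charts when the coefficients are $p$-torsion, since the comparison of two towers only holds up to almost zero modules. We deal with this by proving the correspondence in infinite rank and applying it to the ring of difference operators itself. The result is a bimodule that changes charts for arbitrary coefficients.

We do not know if \eqref{eq:hyp} can be removed. The last assertion of Theorem \ref{t:intro-models} is only proved for $\GL_n$, and we make no claim about flatness of the models.

\subsection{Comparison to the small correspondence and to prismatic theory}
The range $s<s_0$ is that of the small $p$-adic Simpson correspondence. For vector bundles, an isomorphism of moduli stacks of small objects is due to Ansch\"utz--Heuer--Le Bras \cite{AHLB} in the case of good reduction, and to Sheng--Wang \cite{SW} in the semistable case. So the implication ``if'' in Theorem \ref{t:intro-order}.(1) is essentially known. The whole small locus specialises to the origin of $\fA_k$ in Theorem \ref{t:intro-main}, so it only sees connections with nilpotent $p$-curvature.

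Proposition \ref{p:descent} is modelled on the work of Morrow--Tsuji \cite[\S1]{MT} on generalised representations of finite rank over $A_{\inf}$. From there we take both the descent to $q$-connections and the use of all $|\rho'|>|\rho|$ to absorb almost zero terms. On generic fibres, the Simpson gerbe of Bhatt--Zhang gives a twisted correspondence in any dimension, see \cite[\S4]{Bha}. The same notes report on sheared prismatisation, ongoing work of Bhatt, Kanaev, Mathew, Vologodsky and Zhang that removes nilpotence conditions from the prismatic theory. It may well give another construction of our coefficient category for $\rho=\zeta_p-1$. We do not use it.

\subsection{Comparison to the mod $p$ theory}
Once the coefficient category and the torsor $\fH$ are available, the twisting argument in \S\ref{s:twist} is the one of \cite{CZ} and \cite{HX}. Logarithmic versions of \eqref{eq:CZ} have been studied by de Cataldo--Zhang \cite{dCZ} and by Barz \cite{Bar}. The idea that the Higgs side should then live on a stacky Frobenius twist appears in \cite{Bar}.

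\subsection{Structure of the article}
After the recollections in \S\ref{s:notation}, we construct the category of modules with $\rho$-connection in \S\ref{s:local}. Its moduli stacks are the subject of \S\ref{s:moduli}, where Theorem \ref{t:intro-models} is proved. Theorems \ref{t:intro-main} and \ref{t:intro-order} are proved in \S\ref{s:main} and \S\ref{s:order}.

\section{Notation and recollections}\label{s:notation}
\subsection{Setup}\label{s:setup}
We fix compatible roots of unity $\zeta_{p^n}$ and use them to drop Tate twists. A \emph{formal stack} $\mathfrak M$ is a stack on the $\O_K$-algebras in which $p$ is nilpotent. It is \emph{algebraic} if its reduction modulo each $p^j$ is an algebraic stack locally of finite presentation. For a $p$-complete algebra $A$ we set $\mathfrak M(A)=\varprojlim_j\mathfrak M(A/p^j)$. The generic fibre $\mathfrak M_\eta$ is the v-stackification of $S\mapsto\mathfrak M(\O^+(S))$ on affinoid perfectoid spaces over $K$. We write $\nu$ for the projection from a v-site to the \'etale site.

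A \emph{chart} of a formal model $\fX$ of $X$ is an affine open $U=\Spf R\subseteq\fX$ with an \'etale map
\[f:U\to\Spf\O_K\langle T,T^*\rangle/(TT^*-\varpi),\qquad 0\neq\varpi\in\O_K.\]
Near a smooth point we can take $\varpi=1$. By a \emph{semistable model} we mean a proper formal model that is covered by charts, and such that each rational component of $\fX_k$ contains at least two nodes. Such models exist by the stable reduction theorem \cite{BL}. They remain semistable after \emph{subdividing a node}, that is, blowing up $(T,a)$ at the node for some $|\varpi|<|a|<1$.

The dualising sheaf $\omega$ of $\fX$ is generated by $\dlog T$ on each chart. It is pulled back from the stable model if $g\geq2$, and trivial if $g=1$. The modules $\rH^0(\fX,\omega^{d})$, $d\geq1$, are free, commute with base change, and do not depend on $\fX$.

\subsection{The regular centraliser}\label{s:J}
Let $T_G\subseteq G$ be a split maximal torus, and let $\ft\subseteq\fg$ be the Lie algebras. Under \eqref{eq:hyp}, the following facts from \cite[\S\S1--2]{Ngo} hold over $\O_K$, see \cite[\S4]{BC}. The quotient $\fc=\ft/W$ is an affine space with homogeneous coordinates of degrees $d_i$, the map $\ft\to\fc$ is finite flat, and there is the Chevalley map $\chi:\fg\to\fc$. There is a $\Gm$-equivariant smooth affine commutative group scheme $J\to\fc$ with a $G\times\Gm$-equivariant homomorphism
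\[a_x:J_{\chi(x)}\to Z_G(x),\qquad x\in\fg,\]
which is an isomorphism over the regular locus. If $G=\GL_n$, then $J$ is the Weil restriction of $\Gm$ from the spectral cover. If $p\nmid|W|$, then $J$ is an open subgroup of $(\Res_{\ft/\fc}T_G)^W$.

As in \cite[\S2.3]{CZ}, the section $x\mapsto x$ over the regular locus descends to a section $\tau$ of $\Lie J$. By density,
\begin{equation}\label{eq:tau}
da_x(\tau(\chi(x)))=x\quad\text{for all }x\in\fg.
\end{equation}
Let $\fg_\omega$ and $\fc_\omega$ be the twists by $\omega$. Sections of $\fc_\omega$ are parametrised by the formal affine space $\fA$ attached to $\bigoplus_i\rH^0(\fX,\omega^{d_i})$. A point $b\in\fA(A)$ gives a group $J_b$ on $\fX_A$ and a section $\tau_b$ of $\Lie J_b\otimes\omega$. The same notation applies over $\A$. For an invertible scalar $z$, equivariance gives
\begin{equation}\label{eq:scale}
J_{z\cdot b}=J_b,\qquad\tau_{z\cdot b}=z\tau_b.
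\end{equation}

\subsection{The theorem of Heuer--Xu}\label{s:HX}
Let $Z$ be a smooth rigid space, or the product of one with a perfectoid space. Every v-$G$-bundle $V$ on $Z$ has a canonical Higgs field $\theta_V$. It is natural in $Z$ and $G$, and it vanishes if and only if $V$ is \'etale-locally trivial. If $V$ is defined on a toric tower with coordinate $T$ by a cocycle $\gamma\mapsto\exp(\theta)$, for a small $\theta\in\fg(Z)$, then $\theta_V=\theta\dlog T$ \cite[\S4.2]{HX}. The Hitchin map of $\CBun_{G,v}$ is $\widetilde h(V)=\chi(\theta_V)$.

Let $\widehat J_b\subseteq J_b$ be the maximal open topologically $p$-torsion subgroup. For a v-$\widehat J_b$-torsor $F$, the logarithm of its class defines a section $\HTlog(F)$ of $\mathrm R^1\nu_*\Lie J_b=\Lie J_b\otimes\Omega$, which vanishes if and only if $F$ is \'etale-locally trivial \cite[\S3.3]{HX}. The same recipe computes the canonical Higgs field of a v-line bundle. The Kummer class of a unit $T$ corresponds to $\dlog T$ under $\mathrm R^1\nu_*\O=\Omega$ \cite[\S3.3]{Sch13}.

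The stacks $\CP$ and $\CH$ classify the $F$ with $\HTlog(F)=0$ and $\HTlog(F)=\tau_b$, respectively. By \cite[\S\S6.1--6.2]{HX}, $\CH$ is a $\CP$-torsor on $\A_v$, and $(F,(E,\varphi))\mapsto F\times^{\widehat J_b}\nu^*E$ defines the equivalence \eqref{eq:HX}.

\subsection{The parameter $\rho$}\label{s:rho}
Fix $0\neq\rho\in\fm$. Let $N=p^m$ be the power of $p$ such that
\[|\zeta_N-1|\leq|\rho|<|\lambda|,\qquad\text{where }\lambda:=\zeta_{pN}-1\text{ and }\zeta_1=1.\]
If equality holds on the left, we call $\rho$ \emph{critical}, rescale it by a unit so that $\rho=\zeta_N-1$, and set $\hbar=1$. Otherwise we set $\hbar=0$. Define
\[r:=(-1)^{N-1}\rho^N/N,\qquad\ell(y):=r^{-1}\log(1+\rho y).\]
The maximum of $|\rho^n/n|$ is attained only at $n=N$ if $\rho$ is not critical, and exactly at $n=N$ and $n=N/p$ if it is. In the second case $\ell(1)=0$. Thus $|r|=s(\rho)$, the series $\ell$ lies in $\O_K\langle y\rangle$, and modulo $\fm$,
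\begin{equation}\label{eq:ell}
\ell\equiv y^N-y^{N/p}\ \text{ if $\rho$ is critical},\qquad\ell\equiv y^N\ \text{ otherwise}.
\end{equation}
For $|\rho|\leq s_0$ we have $s(\rho)=|\rho|$. We also fix $\delta\in\fm$ with $|\delta|>|\rho/\lambda|$ and $|\delta|^N\geq|p|$.

\subsection{Toric towers}\label{s:towers}
For a chart $(U,f)$, let $R_n$ be the base change of $R$ obtained by adjoining $p^n$-th roots of $T$ and $T^*$ with product $\varpi^{1/p^n}$. Let $R_\infty$ be the completed union. Then $U_\infty=\Spa(R_\infty[\frac1p],R_\infty)$ is affinoid perfectoid, and it is the Kummer torsor of $T$ over $U_\eta$, with group $\Gamma=\gamma^{\Z_p}$ (compare \cite[\S3]{CK}). The ring $R_\infty$ is the completed direct sum of the eigenspaces of $\gamma$, and $R_m$ is the sum of those with eigenvalue in $\mu_N$. Hence, as $R_m$-modules,
\[R_\infty=R_m\oplus R^\perp.\]
On $R_m$ we have the operator $\partial=(\gamma-1)/\rho$. On $R^\perp$ the operator $\gamma-1$ is injective, and its image contains $\lambda R^\perp$.

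Since $R_m\otimes k$ is reduced, $R_m$ is the unit ball for the spectral norm. So for any topologically free $R_m$-module $M$ and $0\neq a\in\fm$,
\begin{equation}\label{eq:sat}
\textstyle\bigcap_{|a'|>|a|}a'M=aM.
\end{equation}
The $N$-th power map is an isomorphism
\begin{equation}\label{eq:frob}
R_m/\delta\isom R/\delta^N.
\end{equation}
This is clear on monomials if $f$ is an isomorphism. It follows in general because the relative Frobenius of an \'etale map is an isomorphism. In particular $\Spec(R_m\otimes k)$ is the open subset of $Y_m$ over $U$. Write $t=T^{1/N}$. Then $\dlog t$ generates $\omega_{Y_m}$, and $\partial$ reduces to $\hbar$ times the dual vector field $t\partial_t$.

\section{Modules with $\rho$-connection}\label{s:local}
\subsection{Definitions in a chart}
Fix a chart $(U,f)$.
\begin{definition}
A \emph{$\rho$-connection} on an $R_m$-module $M$ is an $R$-linear map $\nabla:M\to M$ such that
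\[\nabla(ax)=\gamma(a)\nabla(x)+\partial(a)x\qquad(a\in R_m,\ x\in M).\]
Let $\cC_f$ be the category of those $(M,\nabla)$ that are killed by a power of $p$. Let $\cF_f$ be the category of those for which $M$ is the $p$-completion of a free module of finite or countable rank.
\end{definition}
Both are tensor categories, via $\nabla\otimes1+1\otimes\nabla+\rho\nabla\otimes\nabla$ on the (completed) tensor product over $R_m$. The unit is $\mathbf 1=(R_m,\partial)$. Let
\[D=\widehat{\textstyle\bigoplus}_{n\geq0}R_my^n,\qquad ya=\gamma(a)y+\partial(a),\]
be the completed Ore extension. Then $\cC_f$ is the category of $D$-modules killed by a power of $p$. Moreover $D\in\cF_f$, and $\Hom(D,M)=M$ for $M\in\cF_f$.

We set $\theta:=\ell(\nabla)$. We have $\ell(y_1+y_2+\rho y_1y_2)=\ell(y_1)+\ell(y_2)$, and $\ell(\partial)=0$ because $\log$ kills roots of unity. Hence $\theta$ is $R_m$-linear, commutes with $\nabla$, and acts on tensor products as $\theta\otimes1+1\otimes\theta$.

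The operator $\gamma=1+\rho\nabla$ defines a continuous semilinear action of $\Gamma$ on $M$. For $M\in\cC_f$, we use it to descend $M\otimes_{R_m}\O^+$ from $U_\infty$ to an $\O^+$-module $V_f(M)$ on $U_{\eta,v}$. For $M\in\cF_f$ we set $V_f(M)=\varprojlim_jV_f(M/p^j)$. These are $R$-linear tensor functors.

\subsection{Descent to a finite layer}
\begin{definition}
A $p$-torsionfree and $p$-adically complete $\O^+$-module $V$ on $U_{\eta,v}$ has \emph{level $\rho$} if, for all $\rho'\in\fm$ with $|\rho'|>|\rho|$, the $\O^+/\rho'$-module $V/\rho'$ is free of finite or countable rank.
\end{definition}
This notion does not involve $f$.

\begin{prop}\label{p:descent}
The functor $V_f$ is an equivalence from $\cF_f$ to the category of modules of level $\rho$. Moreover, let $V=V_f(M)$, let $|\rho|\leq|\rho''|<|\rho'|<|\lambda|$, and let $(\bar e_i)$ be a basis of $V/\rho''$. Then $M$ has a topological basis that is congruent to $(\bar e_i)$ modulo $\rho'/\lambda$.
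\end{prop}
\begin{proof}
A topological basis of $M\in\cF_f$ is $\Gamma$-invariant modulo $\rho$, so it trivialises $V_f(M)/\rho$. Conversely, let $V$ have level $\rho$, and choose $\rho'',\rho'$ and $(\bar e_i)_{i\in I}$ as in the statement.

\emph{Step 1: a basis on $U_\infty$.} The sheaf $\O^+$ is almost acyclic on $U_\infty$ \cite[\S8]{Sch17}, and cohomology on this qcqs space commutes with direct sums. So $V/\rho''$ is almost acyclic on $U_\infty$. By d\'evissage and repleteness of the v-site, so is $V$. The obstruction to lifting $\bar e_i\bmod\rho'$ to $M_\infty:=V(U_\infty)$ lies in $(\rho''/\rho')\rH^1_v(U_\infty,V)=0$. Lifts $e_i$ form a topological basis of $V|_{U_\infty}$, because they form a basis modulo $\rho'$. Thus $M_\infty=L\widehat\otimes R_\infty$ with $L=\widehat\bigoplus_I\O_K$.

Let $\cE=\Hom_{\O_K}(L,L\widehat\otimes R_\infty)$ be the endomorphism ring of $M_\infty$. It is $p$-complete, $\gamma$ acts on it through $R_\infty$, and it decomposes as $\cE_m\oplus\cE^\perp$. As the $\bar e_i$ are invariant, $\gamma$ acts on $M_\infty$ as $(1+\rho'C)\circ(1\otimes\gamma)$ for some $C\in\cE$.

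\emph{Step 2: a change of basis.} We look for $Z\in(\rho'/\lambda)\cE^\perp$ and $C'\in\cE_m$ with
\[(1+\rho'C)(1+\gamma Z)=(1+Z)(1+\rho'C').\]
This equation is equivalent to
\[C'-(\gamma-1)Z/\rho'=C+C\gamma(Z)-ZC'.\]
By \S\ref{s:towers}, each $Q\in\cE$ is uniquely of the form $C'_Q-(\gamma-1)Z_Q/\rho'$ with $C'_Q\in\cE_m$ and $Z_Q\in(\rho'/\lambda)\cE^\perp$, and both depend linearly on $Q$. The map $Q\mapsto C+C\gamma(Z_Q)-Z_QC'_Q$ is therefore a contraction of $\cE$ with factor $|\rho'/\lambda|<1$. Its fixed point gives a solution. After replacing $e_i$ by $(1+Z)e_i$, we may assume that $C\in\cE_m$.

\emph{Step 3: uniqueness.} Now $M:=L\widehat\otimes R_m$ and $M^\perp:=L\widehat\otimes R^\perp$ are stable under $\gamma$. We have $(\gamma-1)M\subseteq\rho'M$, while $|(\gamma-1)x|\geq|\lambda||x|$ for $x\in M^\perp$. Hence
\begin{equation}\label{eq:M}
M=\{x\in M_\infty\mid\lambda^{-n}(\gamma-1)^nx\to0\text{ in }M_\infty[\tfrac1p]\}.
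\end{equation}
So $M$ does not depend on the choices. Letting $|\rho'|$ tend to $|\rho|$, we obtain $(\gamma-1)M\subseteq\rho M$ from \eqref{eq:sat}. Then $\nabla=(\gamma-1)/\rho$ is a $\rho$-connection and $V=V_f(M)$. Formula \eqref{eq:M} also recovers any $M\in\cF_f$ from $V_f(M)$, and it is functorial. This proves full faithfulness.
\end{proof}

\subsection{Change of chart}
Let $f'$ be a second chart on $U$. We mark all objects attached to it with a prime. Proposition \ref{p:descent} gives an $R$-linear tensor equivalence
\[\Phi=V_{f'}^{-1}\circ V_f:\cF_f\isom\cF_{f'},\]
which is transitive in the charts and compatible with shrinking $U$.

\begin{prop}\label{p:change}
Let $M\in\cF_f$, $M'=\Phi(M)$ and $V=V_f(M)$.
\begin{enumerate}
\item We have $R_m/\delta=R'_m/\delta$ inside $\rH^0(U_\eta,\O^+/\delta)$, and $M/\delta=M'/\delta$ inside $\rH^0(U_\eta,V/\delta)$.
\item We have $\Phi(\theta)\dlog T=\theta'\dlog T'$.
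\item On $M\otimes k=M'\otimes k$ we have $\nabla\dlog t=\nabla'\dlog t'$.
\end{enumerate}
\end{prop}
\begin{proof}
Write $\dlog T'=u\dlog T$ with $u\in R^\times$. Let $c,c'\in\rH^1_v(U_\eta,\Z_p)$ be the classes of the two towers.

(1) The $N$-th power map $\O^+/\delta\to\O^+/\delta^N$ is injective. By \eqref{eq:frob}, both rings therefore consist of the sections whose $N$-th power lies in $R/\delta^N$. A topological basis of $M$ is a basis of $V/\rho$. Apply the last part of Proposition \ref{p:descent} to it, for the chart $f'$ and with $|\rho'/\lambda|\leq|\delta|$. This gives a topological basis of $M'$ that is congruent to it modulo $\delta$.

(2) The difference $\theta-u\Phi^{-1}(\theta')$ is an endomorphism of the identity functor of $\cF_f$. So it is multiplication by an element $\sum a_ny^n\in D$. For $z\in\O_K$, let $M_z=R_me$ with $\nabla e=ze$. Our element sends $e$ to $\sum a_nz^ne$. If this is zero for all $z$, then all $a_n$ vanish. We may thus assume that $M=M_z$.

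By the proof of (1), $M'$ has a generator $e'\equiv e\bmod\delta$. Write $\gamma'e'=he'$ with $h\in1+\rho R'_m$. The cocycles $\gamma\mapsto1+\rho z$ and $\gamma'\mapsto h$ then define the same class in $\rH^1_v(U_\eta,1+\delta\O^+)$. We apply $\log$. The cocycle $\gamma'\mapsto\log h$ is cohomologous to the one given by the average
\begin{equation}\label{eq:average}
\textstyle\frac1N\sum_{i=0}^{N-1}\gamma'^i(\log h)=\frac1N\log(\gamma'^N|M')=r\theta'.
\end{equation}
Hence $\theta c=\theta'c'$ in $\rH^1_v(U_\eta,\O)=\Omega(U_\eta)$, which is the claim.

(3) Set $\epsilon=\rho/\delta$, so that $|\epsilon|<|\lambda|$. We first show that
\begin{equation}\label{eq:cup}
M/\delta\to\epsilon\rH^1_v(U_\eta,V/\rho),\qquad x\mapsto c\cup\epsilon x
\end{equation}
is bijective. The group $\rH^1(\Gamma,M_\infty/\rho)$ is the direct sum of $M/\rho$ and a module killed by $\lambda$. It maps almost isomorphically to $\rH^1_v(U_\eta,V/\rho)$, and on $M/\rho$ this map is $c\cup-$. By \eqref{eq:sat}, $M/\rho$ has no non-zero element killed by $\fm$. So $c\cup-$ is injective on $M/\rho$, and \eqref{eq:cup} is injective. Any class in the target of \eqref{eq:cup} lies in $c\cup\epsilon'(M/\rho)$ for all $|\epsilon|<|\epsilon'|\leq|\lambda|$. By injectivity and \eqref{eq:sat}, it lies in $c\cup\epsilon(M/\rho)$.

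The case $M=\mathbf 1$ gives $w\in R_m/\delta$ with $\epsilon c'=c\cup\epsilon w$. Now consider the Bockstein map $\rH^0(U_\eta,V/\rho)\to\rH^1_v(U_\eta,V/\rho)$. It sends $x\in M$ to $c\cup\nabla x$, and $x'\in M'$ to $c'\cup\nabla'x'$. If $x\equiv x'\bmod\delta$, then $\epsilon x\equiv\epsilon x'\bmod\rho$, and so
\[c\cup\epsilon\nabla x=c'\cup\epsilon\nabla'x'=c\cup\epsilon w\nabla'x'.\]
By \eqref{eq:cup}, we get $\nabla=w\nabla'$ on $M/\delta$, for every $M$.

It remains to see that $w$ reduces to $\dlog t'/\dlog t=\bar u^{1/N}$. If $\rho$ is critical, take $M=\mathbf 1$. This gives $t\partial_t=\bar w\,t'\partial_{t'}$, as required. If not, take $M=M_z$ with $z=1$. Modulo $\fm$, the operators $\nabla=1$ and $\nabla'$ are linear, and their $N$-th powers are $\theta$ and $\theta'$ by \eqref{eq:ell}. So (2) gives $\bar w^N=\bar u$.
\end{proof}

\subsection{Torsion coefficients and gluing}\label{s:glue}
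\begin{prop}\label{p:torsion}
The functor $\Phi$ induces an $R$-linear tensor equivalence $\Phi:\cC_f\isom\cC_{f'}$ with $V_{f'}\Phi=V_f$. It is transitive in the charts and compatible with shrinking $U$. There is a tensor identification $M/\delta=\Phi(M)/\delta$ of $R_m/\delta$-modules, and Proposition \ref{p:change}.(2) and (3) remain true. The identification lifts to a natural isomorphism of $R$-modules $M\simeq\Phi(M)$.
\end{prop}
\begin{proof}
Right multiplication on $D$ makes $B=\Phi(D)$ a $(D',D)$-bimodule. By Proposition \ref{p:change}.(1), $B/\delta=D/\delta$ as right modules. As $B$ and $D$ are complete and torsionfree, any lift $\beta\in B$ of $1$ is a basis of the right $D$-module $B$. For $M\in\cF_f$, the identity $M=\Hom(D,M)$ gives a natural map $B\otimes_DM\to\Phi(M)$. Modulo $\delta$ it is the identity of $M/\delta$, so it is an isomorphism.

For $M\in\cC_f$ we define $\Phi(M)=B\otimes_DM$. The last assertion holds via $x\mapsto\beta\otimes x$. Every $M$ has a presentation by direct sums of copies of some $D/p^j$. The functors $\Phi$, $V_f$, $\otimes$, restriction, and reduction modulo $\delta$ or $\fm$ all commute with these sums and with cokernels. A natural isomorphism between composites of such functors is thus given by its value when all arguments are $D$, compatibly with the right $D$-actions. Identities between natural maps can be checked there as well. So all other assertions follow from the corresponding ones for $\cF_f$. In particular, transitivity shows that $\Phi$ is an equivalence.
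\end{proof}

\begin{definition}
Let $A$ be an $\O_K$-algebra in which $p$ is nilpotent, and let $S$ be \'etale over $\fX_A$. Over a chart, consider quasi-coherent $R_m\otimes_R\O_S$-modules with an $\O_S$-linear $\rho$-connection. We glue these categories by means of $\Phi$, and denote the resulting $\O_S$-linear tensor category by $\cC(S)$.
\end{definition}

Proposition \ref{p:torsion} has three immediate consequences.
\begin{enumerate}
\item[(a)] Each $M\in\cC(S)$ has a canonical Higgs field $M\to M\otimes\omega$, given in a chart by $\theta\dlog T$. We again call it $\theta$.
\item[(b)] If $A$ is a $k$-algebra, then $\cC(\fX_A)$ is the tensor category of quasi-coherent modules with $\hbar$-connection on $Y_{m,A}$. Here a $0$-connection is a Higgs field.
\item[(c)] Whether $M$ is flat, faithfully flat, or finite locally free over $R_m\otimes_R\O_S$ does not depend on the chart.
\end{enumerate}
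For (c), note that $M$ has one of these properties if and only if it is flat over $A$ and $M/\delta$ has the property, see \cite[06A5]{Stacks}. Both conditions are preserved by $\Phi$.

\begin{lemma}\label{l:D}
There is a sheaf $\cD$ of $\O_\fX$-algebras, locally isomorphic to $D$, such that $\cC(\fX_A)$ is equivalent to the category of quasi-coherent $\cD\otimes A$-modules, functorially in $A$.
\end{lemma}
\begin{proof}
Cover $\fX$ by finitely many charts. On each overlap, choose an isomorphism between the two forgetful functors to $\O_\fX$-modules as in Proposition \ref{p:torsion}. These satisfy the cocycle condition modulo $\delta$. The endomorphism ring of the forgetful functor on $\cC_f$ is $D$. So the algebras $D/\delta$ glue to a quasi-coherent sheaf. If the cocycle condition holds modulo $\delta^n$, its failure modulo $\delta^{n+1}$ is a \v Cech $2$-cocycle in this sheaf. It is a coboundary because $\fX$ is a curve, so we can correct the isomorphisms by elements of $1+\delta^nD$. In the limit the forgetful functors glue, and hence so do the algebras $D$.
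\end{proof}

\section{The formal moduli stacks}\label{s:moduli}
\subsection{Torsors with $\rho$-connection}\label{s:torsors}
We think of commutative algebras in $\cC(S)$ as affine schemes in $\cC(S)$, and call their morphisms \emph{horizontal}. Every affine $S$-scheme $Z$ gives such an object, with algebra $\O_Z\otimes\mathbf 1$.

\begin{definition}
Let $\cG$ be a smooth affine $S$-group. A \emph{$\cG$-torsor in $\cC(S)$} is an affine scheme $P$ in $\cC(S)$ with a right $\cG$-action, such that $\O_P$ is faithfully flat and $P\times\cG\to P\times P$ is an isomorphism. We define $\fBun_{G,\rho}(A)$ to be the groupoid of $G$-torsors in $\cC(\fX_A)$.
\end{definition}

In a chart, $P$ is a torsor over $R_m\otimes_R\O_S$ with a compatible $\rho$-connection on its algebra of functions. For $\GL_n$, it is the same as a locally free object of rank $n$. The operator $\theta$ is an invariant derivation of $\O_P$ that commutes with $\nabla$. It thus defines a horizontal equivariant map
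\[\theta_P:P\to\Lie\cG\otimes\omega.\]
We normalise its sign so that it induces $\theta$ on associated vector bundles.

The ring $R_m\otimes_R\O_S$ defines a universal homeomorphism onto the chart, so the underlying torsor is trivial \'etale-locally on $S$. To describe $\nabla$ in this case, define a smooth affine $S$-scheme $\cG^{[\rho]}$ by
\[\cG^{[\rho]}(\Lambda)=\ker\big(\cG(\Lambda[z]/(z^2-\rho z))\xrightarrow{z\mapsto0}\cG(\Lambda)\big).\]
Its special fibre is $\Lie\cG$. Compatibility of $\nabla$ with multiplication says exactly that $1+z\nabla$ is a ring homomorphism. So on the trivial torsor, the possible $\nabla$ correspond to left translations by the elements of $\cG^{[\rho]}(R_m\otimes_R\O_S)$.

\begin{theorem}\label{t:models}
\begin{enumerate}
\item The formal stack $\fBun_{G,\rho}$ is algebraic. Its special fibre is the stack of $G$-bundles with $\hbar$-connection on $Y_m$.
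\item The rule $P\mapsto\chi(\theta_P)$ defines a morphism $\fBun_{G,\rho}\to\fA$.
\item There is a morphism $(\fBun_{G,\rho})_\eta\to\CBun_{G,v}$, $P\mapsto P_v$, such that the canonical Higgs field of $P_v$ is $r\theta_P$. It lies over $\fA_\eta\isom\A(s(\rho))$, $b\mapsto r\cdot b$.
\item $\fBun_{\GL_n,\rho}(\O_K)$ is the groupoid of $\O^+$-modules on $X_v$ that have level $\rho$ and rank $n$ Zariski-locally on $\fX$. A v-vector bundle $V$ on $X$ has such a lattice after subdividing the nodes of $\fX$ if and only if $\widetilde h(V)\in\A(s(\rho))$.
\end{enumerate}
\end{theorem}
The proof occupies the rest of this section.

\subsection{Algebraicity and the Hitchin map}
\begin{proof}[Proof of Theorem \ref{t:models}.(1)]
The special fibre is described by \S\ref{s:glue}.(b). For algebraicity we work over $\O_K/p^j$. The stack of finitely presented $A$-flat modules $\mathcal M$ on $\fX_A$ is algebraic and locally of finite presentation. For finitely presented $\mathcal N$, the functor $\underline{\Hom}(\mathcal N,\mathcal M)$ is affine and finitely presented over $A$. See \cite[08WC, 08K6]{Stacks}.

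The algebra $\cD/p^j$ of Lemma \ref{l:D} is locally finitely presented. It is therefore the quotient of the tensor algebra of a finitely presented module $\mathcal N_0$ by the ideal generated by the image of a finitely presented module $\mathcal N_1$. An action of $\cD$ on $\mathcal M$ is a map $\mathcal N_0\otimes\mathcal M\to\mathcal M$ for which the induced map $\mathcal N_1\otimes\mathcal M\to\mathcal M$ vanishes. So actions are parametrised by a finitely presented affine scheme. The same holds for $\cD$-linear maps between two such modules. Being locally free of rank $n$ over $R_m\otimes A$ in all charts is an open condition on $\Spec A$, by the fibrewise criterion of flatness and properness of $\fX$. This settles the case of $\GL_n$.

In general, choose $G\hookrightarrow\GL_n$ over $\Z_p$. The quotient $\GL_n/G$ is affine of finite type since $G$ is reductive \cite[\S9]{Alp}. Write its ring as $\operatorname{Sym}(\Sigma_0)/(\Sigma_1)$ for finite free representations $\Sigma_0,\Sigma_1$ of $\GL_n$. A reduction to $G$ of a $\GL_n$-torsor $P$ in $\cC(\fX_A)$ is a horizontal section of $P/G$. This is a morphism $P\times^{\GL_n}\Sigma_0\to\mathbf 1$ for which the induced morphism $P\times^{\GL_n}\Sigma_1\to\mathbf 1$ vanishes. Hence $\fBun_{G,\rho}\to\fBun_{\GL_n,\rho}$ is affine and finitely presented.
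\end{proof}

\begin{proof}[Proof of Theorem \ref{t:models}.(2)]
The map $\chi\circ\theta_P$ is $G$-invariant. In a chart, its coordinates are therefore elements of $R_m\otimes A$ killed by $\partial$. We must show that they lie in the direct summand $R\otimes A$; they then glue, since $\theta_P$ does not depend on the chart. The smooth locus of a family of nodal curves is schematically dense, so we may assume that $\varpi=1$. Then $R_m=\bigoplus_{i=0}^{N-1}Rt^i$.

\'Etale-locally, $P$ is pulled back from the universal $\rho$-connection on the trivial torsor. This lives over the completed coordinate ring $\Lambda$ of $\Res_{R_m/R}G^{[\rho]}$. That scheme is smooth over $R$, so $\Lambda$ is $p$-torsionfree. Since $\partial t^i=\rho^{-1}(\zeta_N^i-1)t^i$, the kernel of $\partial$ on $R_m\otimes_R\Lambda$ is $\Lambda$. The claim follows by specialisation.
\end{proof}

\subsection{The generic fibre}\label{s:generic}
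Let $S$ be affinoid perfectoid over $K$, and let $A=\O^+(S)$. Let $\cG$ be $G$, or $J_b$ for some $b\in\fA(A)$. Let $P$ be a compatible system of $\cG$-torsors in the categories $\cC(\fX_{A/p^j})$. In a chart, $P$ is a torsor over $\Spf(R_m\widehat\otimes A)$ with a continuous $\Gamma$-action. Its $\O^+$-points form a $\cG(\O^+)$-torsor on $(U_\infty\times S)_v$, which descends to $U_\eta\times S$. The descended sheaf consists of the compatible systems of $A$-linear maps of $\O^+$-algebras $V_f(\O_P/p^j)\to\O^+/p^j$. By Proposition \ref{p:torsion}, these sheaves glue over $X\times S$. We let $P_v$ be the pushout to $\cG(\O)$. The construction commutes with contracted products.

\begin{proof}[Proof of Theorem \ref{t:models}.(3)]
We have to compare $r\theta_P$ with the canonical Higgs field of $P_v$. By naturality in $G$, we may assume that $P$ is a locally free module $M$. Restriction to the smooth locus is injective on $R_\infty\widehat\otimes A$, so we may also assume that $\varpi=1$. For $n\geq m$, pull back to the finite \'etale cover of $U_\eta\times S$ defined by $R_n$. It has the toric coordinate $T^{1/p^n}$. The group of its tower is generated by $\gamma^{p^n}$, which acts on $M$ as $\exp(p^nr\theta)$ for $n\gg0$. The bound for smallness is the same for all these covers, as they have formal \'etale charts. By \S\ref{s:HX}, the canonical Higgs field is thus $p^nr\theta\dlog T^{1/p^n}=r\theta\dlog T$.
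\end{proof}

\begin{lemma}\label{l:HTlog}
Let $F$ be a $J_b$-torsor as above. Any \'etale-local trivialisation of its underlying torsor in a chart defines a reduction of $F_v$ to $\widehat J_b$ with $\HTlog=r\theta_F$.
\end{lemma}
\begin{proof}
In the trivialisation, $\gamma$ acts through a section $h\equiv1\bmod\rho$ of $J_b$. Congruence subgroups are open and topologically $p$-torsion, so $h$ lies in $\widehat J_b$. As in \eqref{eq:average}, the class of the cocycle $\gamma\mapsto\log h$ is $r\theta_F$.
\end{proof}

\subsection{Existence of lattices}
\begin{proof}[Proof of Theorem \ref{t:models}.(4)]
The first sentence follows from Proposition \ref{p:descent}. It shows that lattices of level $\rho$ remain so after subdividing nodes. The implication ``only if'' follows from (3), as $\fA$ does not depend on the model.

Conversely, let $\widetilde h(V)\in\A(s(\rho))$. Then $\widetilde h(V^\vee)=r\cdot b$ with $b\in\fA(\O_K)$. Let $\mathcal B=\operatorname{Sym}(\omega^\vee)/I_b$ be the algebra of the spectral curve of $b$. Via $\theta$, the algebra $\operatorname{Sym}(\omega^\vee)$ maps to the centre of $\cD$. Set $P=\cD/I_b\cD$. In a chart,
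\[P=R_m\otimes_R\mathcal B\langle y\rangle/(\ell(y)-\theta).\]
By \eqref{eq:ell} and Weierstrass division, this is free of rank $N$ over $R_m\otimes_R\mathcal B$. So $P\in\fBun_{\GL_{nN},\rho}(\O_K)$, and $P_v$ is locally free over $\nu^*\mathcal B_\eta$.

By \cite[Theorem 1.1]{Heu} and its construction, there is an exact equivalence between v-vector bundles and Higgs bundles on $X$. It matches canonical Higgs fields with Higgs fields, and on $\mathcal B_\eta$-modules it is the twist by an invertible $\nu^*\mathcal B_\eta$-module. Here $\mathcal B_\eta$ acts through $r^{-1}$ times the Higgs field. Thus $V^\vee$ corresponds to a coherent sheaf $E$ on the spectral curve, and $P_v$ to a vector bundle $E_0$ of positive rank on it. By GAGA, $E$ has a presentation by finite sums of twists of $E_0$ by powers of an ample line bundle on $\fX$. Transporting this back and dualising, we obtain an exact sequence
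\[0\to V\to P_{0,v}\xrightarrow{\psi}P_{1,v},\]
where $P_0,P_1$ are lattices of level $\rho$ and $\psi$ has constant rank $q$. After scaling, $\psi$ preserves the lattices. By Proposition \ref{p:descent} it comes from a morphism $P_0\to P_1$. Its kernels $M$ in the various charts are compatible with $\Phi=B\otimes_D-$, and $M[\frac1p]$ is a direct summand of $P_0[\frac1p]$ that defines $V$. It remains to arrange that $M$ is locally free.

Over the smooth locus this is automatic. Indeed, $M$ is $\O_K$-flat, and it is finitely presented because $R_m$ is coherent. Since $P_0/M$ is $\O_K$-flat, $M\otimes k$ embeds into $P_0\otimes k$. It is therefore locally free on the smooth curve, and so is $M$.

Near a node, choose bases of $P_0$ and $P_1$, and consider the non-zero $q\times q$ minors of $\psi$. They have finitely many zeros. Subdivide the node so that, on the open annulus over each new node, none of them vanishes and one of them has maximal absolute value throughout. The new charts have constant multiples of $T$ as coordinates, so $\psi$ keeps its matrix. The quotients of the minors by the maximal one are analytic on the generic fibre of a Zariski neighbourhood of the new node. They are bounded by $1$ at the generic points of both branches, hence integral near the node. By Cramer's rule, $M$ is a direct summand of $P_0$ there.
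\end{proof}

\section{The integral non-abelian Hodge correspondence}\label{s:main}
In this section we assume $|\rho|\leq s_0$. So either $\rho=\zeta_p-1$ and $N=p$, or $|\rho|<s_0$ and $N=1$. The second case will be used in \S\ref{s:order}.

\subsection{Cartier descent}
The stack $[\Spf R_m/\mu_N]$ maps isomorphically to $U$ away from the nodes, and also on the generic fibre. Choose a chart at each node that contains no other node, and glue these stacks to the smooth locus of $\fX$. We obtain a twisted curve $\cX$ in the sense of \cite{AOV}. It is proper, flat and tame, with coarse space $\fX$.

\begin{lemma}\label{l:Cartier}
For $S$ \'etale over $\fX_A$, the objects of $\cC(S)$ with $\theta=0$ form the tensor category of quasi-coherent modules on $\cX\times_\fX S$. If $P$ corresponds to a torsor $E$ on $\cX$ in the setting of \S\ref{s:generic}, then $P_v=\nu^*E_\eta$.
\end{lemma}
\begin{proof}
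By \eqref{eq:ell}, the series $\ell$ is a unit times $\prod_{i\in\Z/N}(y-y_i)$, where $y_i=(\zeta_N^i-1)/\rho$. The $y_i$ are distinct modulo $\fm$, and $y_i+y_j+\rho y_iy_j=y_{i+j}$. A $\rho$-connection with $\ell(\nabla)=0$ is therefore the same as a $\Z/N$-grading compatible with that of $R_m$, that is, a $\mu_N$-equivariant structure. Away from the nodes, the resulting equivalence is $\mathcal M\mapsto\mathcal M\otimes\mathbf 1$. This does not depend on the chart, so the equivalences glue. The last assertion holds because $\gamma$ acts as $\zeta_N\in\mu_N(\O_K)$.
\end{proof}

For $b\in\fA(A)$, let $\fP(b)$ be the groupoid of $J_b$-torsors on $\cX_A$. Let $\fHig_G(b)$ be the groupoid of $G$-bundles on $\cX_A$ with an $\omega$-valued Higgs field of Hitchin image $b$. Lemma \ref{l:Cartier} describes both in terms of $\cC(\fX_A)$, so they do not depend on the charts at the nodes.

\subsection{The torsor $\fH$}
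\begin{definition}
Let $\fH(b)$ be the groupoid of $J_b$-torsors $F$ in $\cC(\fX_A)$ with $\theta_F=\tau_b$.
\end{definition}

\begin{prop}\label{p:torsor}
The formal stack $\fH$ is algebraic, and $\fH\to\fA$ is smooth and surjective. It is a $\fP$-torsor for the \'etale topology.
\end{prop}
We need a bound for the cohomology of the regular centraliser.
\begin{lemma}\label{l:H2}
Let $\kappa\supseteq k$ be an algebraically closed field and $b\in\fA(\kappa)$. Then the \'etale cohomology group $\rH^2(\fX_\kappa,J_b)$ has no $p$-torsion.
\end{lemma}
\begin{proof}
For any proper curve $Z$ over $\kappa$, possibly non-reduced, we have $\rH^2(Z,\Gm)=0$. For $G=\GL_n$, apply this to the spectral curve. If $p\nmid|W|$, let $\pi:Z\to\fX_\kappa$ be the cameral cover. The Weil restriction $\pi_*T_G$ has connected fibres. So the norm $\pi_*T_G\to(\pi_*T_G)^W$ lands in the open subgroup $J_b$. Hence multiplication by $|W|$ on $\rH^2(\fX_\kappa,J_b)$ factors through $\rH^2(Z,T_G)=0$.
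\end{proof}

\begin{proof}[Proof of Proposition \ref{p:torsor}]
The field $\theta_F$ is additive in contracted products. By Lemma \ref{l:Cartier}, $\fH$ is therefore a pseudo-torsor under $\fP$.

\emph{Local objects.} Over a chart, a section of $J_b^{[\rho]}$ defines a $\rho$-connection on the trivial torsor. Taking its Higgs field gives a morphism of smooth schemes $J_b^{[\rho]}\to\Lie J_b$. By \eqref{eq:ell}, its special fibre is, up to sign,
\[x\mapsto x^{[p]}-x\quad\text{if }N=p,\qquad x\mapsto x\quad\text{if }N=1.\]
As $J_b$ is commutative, this is an endomorphism of a vector group with bijective differential. So the morphism is \'etale and surjective. Thus a torsor $F_0$ with $\theta_{F_0}=\tau$ exists on an \'etale cover $S$ of $\fX\times\fA$.

\emph{Algebraicity and smoothness.} By Lemma \ref{l:Cartier}, the difference of the two pullbacks of $F_0$ to $S\times_{\fX\times\fA}S$ is a $J$-torsor on the corresponding \'etale cover of $\cX\times\fA$. It is the gluing datum of a $J$-gerbe on $\cX\times\fA$. The functor $F\mapsto F|_S\otimes F_0^{-1}$ identifies $\fH$ with the stack of sections of this gerbe, that is, with its Weil restriction to $\fA$. Let a stack be quasi-separated and locally of finite presentation, with affine stabilisers. By \cite[Theorem 1.3]{HR}, its Weil restriction along a proper flat finitely presented morphism is algebraic and locally of finite presentation. So $\fH$ is algebraic. The obstruction to lifting a section along a square-zero ideal $I$ lies in $\rH^2(\cX_A,\Lie J_b\otimes I)$. This group vanishes because $\cX$ is tame and $\fX$ is a curve. Hence $\fH\to\fA$ is smooth.

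\emph{Surjectivity.} Let $b\in\fA(\kappa)$ be as in Lemma \ref{l:H2}. Over the strict henselisation at each node $x$, fix a local object $F_x$ given by a section of $\Lie J_b$ as above. Then $F_x^{\otimes p}$ is trivial, since $p=0$ in $\kappa$. For $i\in\Z/p$, let $\mathcal K_i$ be the stack on the \'etale site of $\fX_\kappa$ of those $J_b$-torsors $F$ in $\cC$ that have $\theta_F=i\tau_b$ and are isomorphic to $F_x^{\otimes i}$ at each node $x$. By Lemma \ref{l:Cartier}, it is a $J_b$-gerbe. Contracted products show that $[\mathcal K_i]+[\mathcal K_j]=[\mathcal K_{i+j}]$ in $\rH^2(\fX_\kappa,J_b)$. So $[\mathcal K_1]$ is $p$-torsion, and it vanishes by Lemma \ref{l:H2}. Hence $\fH(b)\neq\emptyset$.

A smooth surjection has sections \'etale-locally modulo $p$. Over affine formal schemes these lift by smoothness.
\end{proof}

\subsection{Twisting}\label{s:twist}
Let $\CP^J$ be the v-stack on $\A$ generated by the \'etale $J_b$-torsors, and let $\CH^J=\CH\times^{\CP}\CP^J$. As $\CP$ acts on Higgs bundles through $\CP^J$, the source of \eqref{eq:HX} is equal to $\CH^J\times^{\CP^J}\CHig_G$.

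\begin{theorem}\label{t:main}
Let $|\rho|\leq s_0$. The contracted product defines an equivalence over $\fA$
\[\fS:\fH\times^{\fP}\fHig_G\isom\fBun_{G,\rho},\qquad(F,(E,\varphi))\mapsto F\times^{J_b}E.\]
\begin{enumerate}
\item The rules $F\mapsto F_v$ and $(E,\varphi)\mapsto(E_\eta,r\varphi)$ define morphisms $\fP_\eta\to\CP^J$, $\fH_\eta\to\CH^J$ and $(\fHig_G)_\eta\to\CHig_G$ over $b\mapsto r\cdot b$. Together with $P\mapsto P_v$, they intertwine $\fS_\eta$ and $\mathscr S$.
\item Let $\rho=\zeta_p-1$. On the special fibre, $\theta_P$ is the $p$-curvature of the connection $P$ on $Y_1$. If $\fX$ is smooth, $g\geq2$ and $p\nmid|W|$, then $\fH_k$ and $\fS_k$ are the torsor and the equivalence in \eqref{eq:CZ}.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $b\in\fA(A)$. Consider pairs $(P,\varphi)$, where $P$ is a $G$-torsor in $\cC(\fX_A)$ and $\varphi:P\to\fg_\omega$ is horizontal and equivariant with $\chi\circ\varphi=b$. By Lemma \ref{l:Cartier}, the pairs with $\theta_P=0$ form $\fHig_G(b)$. The pairs with $\theta_P=\varphi$ form the fibre of $\fBun_{G,\rho}$ over $b$.

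The group $J_b$ acts on any such pair by $j\cdot x=x\,a_{\varphi(x)}(j)$. This action is horizontal and independent of charts, because it is a composite of $\varphi$, $a$ and the $G$-action. For a $J_b$-torsor $F$ in $\cC(\fX_A)$, the $J_b$-invariants in $\O_F\otimes\O_P$ therefore define a new pair $(F\times^{J_b}P,\varphi)$. Since $\theta$ acts on tensor products as a derivation, we have
\[\theta_{F\times^{J_b}P}=\theta_P+da_\varphi(\theta_F).\]
If $\theta_F=\pm\tau_b$, the right hand side is $\theta_P\pm\varphi$ by \eqref{eq:tau}. Hence, for $F\in\fH(b)$, twisting by $F$ and by $F^{-1}$ are inverse equivalences between the pairs with $\theta_P=0$ and those with $\theta_P=\varphi$. Contracted products are associative, so we obtain a morphism $\fS$ on the quotient by $\fP$. It is an equivalence because $\fH$ has sections \'etale-locally, by Proposition \ref{p:torsor}.

(1) For $\fP$ and $\fHig_G$, use Lemma \ref{l:Cartier} and \eqref{eq:scale}. Let $S$ be affinoid perfectoid and $F\in\fH(\O^+(S))$. After passing to a v-cover of $S$, there is some $F_1\in\CH(r\cdot b)$. By Lemma \ref{l:HTlog} and \eqref{eq:scale}, the torsor $F_v\otimes F_1^{-1}$ comes \'etale-locally from a $\widehat J_b$-torsor with $\HTlog=0$. So it is \'etale-locally trivial, and $F_v\in\CH^J$. The compatibility with $\mathscr S$ is the natural isomorphism $(F\times^{J_b}E)_v=F_v\times^{J_b}\nu^*E_\eta$.

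(2) By \eqref{eq:ell}, $\theta$ reduces to $\nabla^p-\nabla$. This is the $p$-curvature evaluated on $t\partial_t$, since $(t\partial_t)^{p}=t\partial_t$. If $\fX$ is smooth, Lemma \ref{l:Cartier} reduces to classical Cartier descent. So $\fH_k$ classifies the torsors on $Y_1$ under the Frobenius pullback of $J_b$ with a connection of $p$-curvature $\tau_b$, and $\fS_k$ twists the Frobenius pullback of a Higgs bundle by such a torsor. These are the definitions in \cite[\S3]{CZ}.
\end{proof}

\section{The order of the twist}\label{s:order}
\subsection{An obstruction for line bundles}
Let $\rho=\zeta_p-1$, so that $|r|=s_0$. Let $(U,f)$ be a chart with $\varpi=1$ and irreducible special fibre. Set $Z=U\times\Spf\O_K\langle z^{\pm1}\rangle$.

\begin{lemma}\label{l:line}
Let $u\in R^\times$. No v-line bundle on $Z_\eta$ has canonical Higgs field $rzu\dlog T$.
\end{lemma}
\begin{proof}
Suppose that $L$ is such a bundle. By \eqref{eq:ell}, the equation $\ell(y)=zu$ defines a $\Z/p$-torsor $Z'\to Z$. A generator $\sigma$ acts by $1+\rho y\mapsto\zeta_p(1+\rho y)$. The special fibre of $Z'$ is irreducible with function field $k(U)(y)$, and there $\sigma$ acts by $y\mapsto y+1$.

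Let $Z'_\infty=Z'_\eta\times_{U_\eta}U_\infty$. The cocycle $\gamma\mapsto1+\rho y$ defines a v-line bundle $L'$ on $Z'_\eta$ with canonical Higgs field $\log(1+\rho y)\dlog T=rzu\dlog T$. Hence $L\otimes L'^{-1}$ is an analytic line bundle on $Z'_\eta$. A torsionfree coherent model of it is free at the generic point of $Z'_k$, where the local ring is a valuation ring. After replacing $Z$ by a dense affine open, we may thus assume that $L\simeq L'$ on $Z'_\eta$. Then $L$ has a generator $e$ over $Z'_\infty$ with $\gamma e=(1+\rho y)e$.

As $L$ is defined on $Z_\eta$, the element $\sigma$ also acts on its sections over $Z'_\infty$. Write $\sigma e=he$. The relation $\gamma\sigma=\sigma\gamma$ gives $\gamma h=\zeta_ph$. So $h=wT^{1/p}$ with $w\in\O(Z'_\eta)$. The relation $\sigma^p=1$ now gives
\[\textstyle T\prod_{i=0}^{p-1}\sigma^i(w)=1.\]
The spectral norm on $Z'_\eta$ is multiplicative, so $|w|=1$. We obtain $T\prod_i\bar w(y+i)=1$ in $k(U)(y)$. Comparing leading coefficients at $y=\infty$ shows that $T$ is a $p$-th power in $k(U)$. This is impossible, as $T$ is an \'etale coordinate.
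\end{proof}

\subsection{Sections of the Hitchin map}
\begin{prop}\label{p:nosection}
If $G\neq1$, then $\widetilde h:\CBun_{G,v}\to\A$ has no section over $\A(s_0)$.
\end{prop}
\begin{proof}
Choose a primitive regular cocharacter of $T_G$, and a character $\alpha$ that pairs with it to $1$. Let $\xi\in\ft(\O_K)$ be the derivative of the cocharacter. Choose $\omega_0\in\rH^0(\fX,\omega)$ that is non-zero modulo $\fm$, and a chart $U$ as above on which $\omega_0=u\dlog T$ with $u\in R^\times$. Consider the map from the closed unit disc
\[\mathbb B\to\A(s_0),\qquad z\mapsto\chi(rz\xi\omega_0).\]
A section of $\widetilde h$ would give a v-$G$-bundle $V$ on the rigid surface $X\times\mathbb B$. Write its canonical Higgs field as $\theta_X+\beta\,dz$. By naturality under pullback to $X\times S$ for perfectoid $S\to\mathbb B$, we have $\chi(\theta_X)=\chi(rz\xi\omega_0)$.

Over $K$, the fibre of $\chi$ through the regular semisimple element $\xi$ is $G/T_G$. So over $Z_\eta\subseteq X\times\mathbb B$, the section $\theta_X/(rz\omega_0)$ of the adjoint bundle defines a reduction of $V$ to $T_G$. By naturality in the group, its canonical Higgs field is $rz\xi\omega_0+\beta\,dz$, where $\beta$ now takes values in $\ft$. The function $\chi(\beta)$ extends to $X\times\mathbb B$, so it only depends on $z$. Since $\ft\to\fc$ is finite and $U_\eta$ is connected, $\beta$ only depends on $z$.

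Let $L$ be the pushout of the reduction along $\alpha$. For a point $x\in U_\eta(K)$, let $L_x$ be the pullback of $L$ along $Z_\eta\to Z_\eta$, $(x',z)\mapsto(x,z)$. Then $L\otimes L_x^{-1}$ has canonical Higgs field $rz\omega_0$. This contradicts Lemma \ref{l:line}.
\end{proof}

\begin{theorem}\label{t:order}
Let $G\neq1$, let $a\in K^\times$ and $s=|a|$. Identify $\A(s)$ with $\fA_\eta$ by means of $a$.
\begin{enumerate}
\item The following are equivalent:
\begin{enumerate}
\item $s<s_0$;
\item $\CH$ is trivial over $\A(s)$;
\item $\CHig_G$ and $\CBun_{G,v}$ are isomorphic over $\A(s)$;
\item $\widetilde h$ has a section over $\A(s)$.
\end{enumerate}
\item If $s\leq s_0$, there is an \'etale cover $\fA'\to\fA$ such that the two stacks are isomorphic over $\fA'_\eta$. If $s>s_0$, no smooth cover has this property.
\item For $n\geq1$, the torsor $\CH^{\otimes n}$ is trivial over $\A(s)$ if and only if $|n|s<s_0$.
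\end{enumerate}
\end{theorem}
\begin{proof}
(1) Assume (a) and take $\rho=a$, so that $N=1$ and $r=a$. The trivial $J$-torsor with Higgs field $\tau$ is a section of $\fH_k\to\fA_k$. It spreads out to $\O_K/\delta$ if $|\delta|$ is close enough to $1$. It then lifts to a section $F$ of $\fH$, because $\fH\to\fA$ is smooth and $\fA$ is affine. By Proposition \ref{p:torsion}, $F/\delta$ has a well-defined underlying $J$-torsor on the reduction of $\fX\times\fA$. It is trivial modulo $\fm$, hence trivial after increasing $|\delta|$. A trivialisation is $\Gamma$-invariant in every chart. So it reduces $F_v$ globally to $\ker(J(\O^+)\to J(\O^+/\delta))\subseteq\widehat J$. By Lemma \ref{l:HTlog}, this gives a section of $\CH$ over $\A(s)$, which proves (b).

By \eqref{eq:HX}, (b) implies (c). The Hitchin map of $\CHig_G$ has the Kostant section, so (c) implies (d). Proposition \ref{p:nosection} shows that (d) implies (a).

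(2) For $s\leq s_0$, take an \'etale cover that trivialises $\fH$. By Theorem \ref{t:main}.(1), its generic fibre trivialises $\CH^J$. Now let $s>s_0$, and let $\fA'\to\fA$ be a smooth cover. The inclusion $\A(s_0)\subseteq\A(s)$ is the generic fibre of the map $\fA\to\fA$ given by some scalar $a'\in\fm$. Modulo $a'$ this map is constant, equal to the origin. The origin lifts to $\fA'(\O_K)$. So our map lifts to $\fA'$ modulo $a'$, and then over $\O_K$ by smoothness. An isomorphism over $\fA'_\eta$ would thus give one over $\A(s_0)$, contradicting (1).

(3) The torsor $\CH^{\otimes n}$ classifies the v-$\widehat J_b$-torsors with $\HTlog=n\tau_b$. By \eqref{eq:scale}, its restriction to $\A(s)$ is the pullback of $\CH$ along the isomorphism $\A(s)\to\A(|n|s)$, $b\mapsto n\cdot b$. Now apply (1).
\end{proof}

\end{document}
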